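\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{define}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\easy}{\textsc{easy}}
\newcommand{\hard}{\textsc{hard}}
\DeclareMathOperator{\GP}{GP}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{A traveling salesman theorem for Weil--Petersson curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
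We characterize the compact subsets of the plane that lie on a Weil--Petersson
curve. Square summability of the $\beta$-numbers is not sufficient: one must add
an explicit term for each cluster of the set. We also show that the Loewner energy
of a curve through $\infty$ is comparable to the sum of its squared
$\beta$-numbers, with absolute constants.
\end{abstract}

\noindent keywords: Weil--Petersson curve, Loewner energy, traveling salesman
theorem, $\beta$-numbers, Whitney extension

\tableofcontents

\section{Introduction}

We study the \emph{traveling salesman problem for Weil--Petersson curves}: given a
set $E\subset\C$, decide whether a Weil--Petersson curve passes through $E$, and
estimate the least energy of such a curve.

Our Jordan curves lie in $\C$. A \emph{curve through $\infty$} is the image
$\Gamma$ of a proper, injective, continuous map $\R\to\C$. Its \emph{Loewner
energy} is
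\[
 I(\Gamma):=\frac1\pi\int_{\C\setminus\Gamma}\Big|\frac{h''}{h'}\Big|^2,
\]
where $h$ maps the two sides of $\Gamma$ conformally onto the upper and lower
half-planes and fixes $\infty$. A Jordan curve is \emph{Weil--Petersson} if a
M\"obius map takes it to a curve through $\infty$ of finite energy. By theorems of
Wang \cite{W}, these definitions agree with the original ones, which come from the
Loewner equation and from Teichm\"uller theory \cite{TT}.

For a dyadic square $Q$ of side $\delta_Q$, set
\[
 \beta_E(Q):=\delta_Q^{-1}\inf_{\text{lines }\Lambda}\ \sup_{y\in E\cap 3Q}\dist(y,\Lambda),
 \qquad \cB(E):=\sum_Q\beta_E(Q)^2,
\]
with $\beta_E(Q)=0$ if $E\cap3Q$ is empty. Two theorems form the background.
\begin{itemize}
\item[(1)] (Jones \cite{J}.) A compact set $E$ lies on a rectifiable curve if and
only if $\sum_Q\beta_E(Q)^2\delta_Q<\infty$.
\item[(2)] (Bishop \cite{B}.) A Jordan curve $\Gamma$ is Weil--Petersson if and
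only if $\cB(\Gamma)<\infty$.
\end{itemize}
The first concerns arbitrary sets, while the second concerns only curves. Does
$\cB(E)<\infty$ characterize the subsets of Weil--Petersson curves? As we recall,
this question is raised in the preprint version of \cite{B}. For finite sets, the
curves of least energy are studied by Marshall--Rohde--Wang \cite{MRW}. We know of
no earlier characterization for general sets.

The answer is negative even for countable sets, and we identify the missing term.
Let $E\subset\C$ be closed, with $\#E\ge2$. For a nonempty compact $A\subset E$, put
\[
 d(A):=\diam A,\qquad D(A):=\dist(A,E\setminus A),
\]
where $D(E)=\infty$. We call $A$ a \emph{cluster} if $D(A)>100\,d(A)$, and a
\emph{proper} cluster if also $d(A)>0$ and $A\ne E$. When $d(A)>0$, fix an
\emph{inner chord}, that is, a segment of length $d(A)$ with endpoints in $A$. When
$A\neq E$, fix an \emph{outer chord}, a segment of length $D(A)$ from $A$ to
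$E\setminus A$. Any choices will do. For a proper cluster, let
$\theta(A)\in[0,\pi/2]$ be the angle between the lines containing these chords.
Define
\[
 \cT(E):=\sum_{A\text{ proper}}\frac{\theta(A)^2}{\log\big(D(A)/d(A)\big)},
 \qquad \cS(E):=\cB(E)+\cT(E).
\]

\begin{theorem}\label{t:1}
A compact set $E\subset\C$ with $\#E\ge2$ lies on a Weil--Petersson curve if and
only if $\cS(E)<\infty$ and no proper subset of $E$ is a Jordan curve.
\end{theorem}

The same sum measures the energy. Let $I(E)$ be the infimum of $I(\Gamma)$ over all
curves $\Gamma\supset E$ through $\infty$.

\begin{theorem}\label{t:2}
There are absolute constants $c_0,c,C>0$ with the following properties. Every
closed $E\subset\C$ with $\#E\geq2$ satisfies $c\,\cS(E)\le I(E)$. If
$\cS(E)\le c_0$, or if $E$ is itself a curve through $\infty$, then
\[
 c\,\cS(E)\le I(E)\le C\,\cS(E).
\]
\end{theorem}

A curve through $\infty$ has no clusters, so Theorem \ref{t:2} gives
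$I(\Gamma)\simeq\cB(\Gamma)$. This is a quantitative form of (2) in which the
constants do not depend on the quasicircle constant of $\Gamma$.

\begin{remark}
Some hypothesis is needed for the upper bound in Theorem \ref{t:2}. The set
$E=\R\cup\{i\}$ has $\cS(E)<\infty$ but lies on no curve through $\infty$. We do
not determine the order of magnitude of $I(E)$ for general sets with $\cS(E)$ large.
\end{remark}

We describe the idea of the proof. To draw a curve through $E$, we need a direction
for it at each location and scale. If $E$ has a chord of length about $\delta_Q$
near $Q$, that chord supplies the direction. Otherwise $Q$ sees only a cluster $A$
with $d(A)\ll\delta_Q\ll D(A)$, and no direction is determined at that scale.

Drake--Fefferman--Ren--Skorobogatova \cite{DFRS} met this difficulty when extending
functions from a subset of a line to $L^{2,p}(\R^2)$, $1<p<2$. They call squares of
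the two kinds \easy{} and \hard{}. Their key idea is to collect the \hard{} squares
into groups, each a chain of scales, and to estimate a whole group at once. Every
\hard{} square borrows the slope of the largest square of its group. A discrete
Hardy inequality with weights $2^{(2-p)\ell}$ absorbs the errors.

We use their grouping. Our problem is a curved version of the endpoint $p=2$, where
the weights are equal and that inequality fails. We therefore let the direction turn
at a constant rate along the group, from the outer chord to the inner chord. A turn
by $\theta$ over $L$ scales costs $\theta^2/L$, and the Cauchy--Schwarz inequality
shows that no curve does better. This is the origin of $\cT(E)$. The count of
\easy{} squares from \cite{DFRS} is used as well, to obtain absolute constants in
the bound $I(\Gamma)\le C\cB(\Gamma)$.

Three further ideas come from earlier work. Building a curve from a coherent family
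of lines is Reifenberg's method, developed for sets with holes by David--Toro
\cite{DT}; see also Ghinassi \cite{G}. Viewing the Loewner energy as the Dirichlet
energy of an extended tangent direction is due to Viklund--Wang \cite{VW}. Comparing
$\beta$-numbers with derivatives of conformal maps goes back to Bishop--Jones
\cite{BJ}.

\section{Main Result}

Both theorems are consequences of the following one.

\begin{theorem}\label{t:3}
Let $E\subset\C$ be closed, with $\#E\ge2$.
\begin{itemize}
\item[(a)] If $\Gamma\supset E$ is closed and connected, then
$\cS(E)\le C\cB(\Gamma)$.
\item[(b)] If $\cS(E)\le c_0$, then $E$ lies on a curve $\Gamma$ through $\infty$
with $\cB(\Gamma)\le C\cS(E)$.
\item[(c)] If $E$ is compact, contains no Jordan curve, and has $\cS(E)<\infty$,
then $E$ lies on a Jordan curve $\Gamma$ with $\cB(\Gamma)<\infty$.
\item[(d)] Every curve $\Gamma$ through $\infty$ satisfies
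$c\,\cB(\Gamma)\le I(\Gamma)\le C\cB(\Gamma)$.
\end{itemize}
\end{theorem}

Theorem \ref{t:2} follows from (a), (b) and (d). The necessity in Theorem \ref{t:1}
follows from (a) and Bishop's theorem (2), since no Jordan curve properly contains
another. For the sufficiency, either $E$ is a Jordan curve and (2) applies to it, or
$E$ contains no Jordan curve and we combine (c) with (2).

\section{Constants}

The letters $c,C,C'$ stand for positive absolute constants, which may change from
line to line. A quantity $O(t)$ has modulus at most $Ct$. A constant written $C(K)$
depends only on $K$. In Section \ref{s:curve} we fix an absolute constant
$\eps_0>0$, small enough for the finitely many numerical inequalities used there.

\section{Dyadic Squares and Directions}

\underline{Dyadic squares} are half-open, and all side lengths $2^j$, $j\in\Z$, are
allowed. For $\lambda>1$, $\lambda Q$ is the concentric \emph{open} square of side
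$\lambda\delta_Q$. We write $B(z,r)$ for an open disc, and $Q(z,r)$ for the dyadic
square that contains $z$ and has side in $[r,2r)$. Put
\[
 \beta_E(z,r):=r^{-1}\inf_{\Lambda}\sup_{y\in E\cap B(z,r)}\dist(y,\Lambda).
\]
Since $B(z,r)\subset 3Q(z,r)$, we have
\begin{equation}\label{e:disc}
 \beta_E(z,r)\le 2\beta_E(Q(z,r)).
\end{equation}
A family of discs $B(z_i,r_i)$ is \underline{sparse} if each dyadic square equals
$Q(z_i,r_i)$ for at most $C$ indices $i$.

A \underline{direction} is an element of $\R/\pi\Z$, and
$\angle(\omega,\omega')\in[0,\pi/2]$ is the distance between two directions. A
\underline{chord} of $E$ is a segment joining two distinct points of $E$.

\section{Some Elementary Inequalities}

\begin{lem}\label{l:chord}
Let $0<\lambda\le 1$, and let $\omega,\omega'$ be the directions of two chords of
$E$ that lie in $B(z,r)$ and have length at least $\lambda r$. Then, for all
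$y,y'\in E\cap B(z,r)$,
\[
 \angle(\omega,\omega')+r^{-1}\big|\im\big(e^{-i\omega}(y-y')\big)\big|
 \le C\lambda^{-1}\beta_E(z,r).
\]
\end{lem}

\begin{proof}
Each chord makes an angle at most $C\lambda^{-1}\beta_E(z,r)$ with a line that
realizes $\beta_E(z,r)$, and $y,y'$ lie within $r\beta_E(z,r)$ of that line.
\end{proof}

\begin{lem}\label{l:sparse}
For a sparse family of discs and $K\ge1$, we have
$\sum_i\beta_E(z_i,Kr_i)^2\le C(K)\cB(E)$.
\end{lem}

\begin{proof}
Each dyadic square equals $Q(z_i,Kr_i)$ for at most $C(K)$ indices. Apply
\eqref{e:disc}.
\end{proof}

The next lemma and its proof are the count of \easy{} squares in \cite{DFRS}.

\begin{lem}\label{l:count}
Let $Z\subset\C$ be finite and $K>1$. At most $C(K)\#Z$ dyadic squares $Q$ satisfy
$\diam(Z\cap KQ)\ge\delta_Q/K$.
\end{lem}

\begin{proof}
The well-separated pairs decomposition \cite{CK} gives at most $C\#Z$ pairs
$(z_\nu,z_\nu')$ such that any distinct $z,z'\in Z$ satisfy
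$|z-z_\nu|+|z'-z_\nu'|\le|z-z'|/100$ for some $\nu$. So for each $Q$ in question
there is $\nu$ with $z_\nu,z'_\nu\in 2KQ$ and $|z_\nu-z_\nu'|\ge\delta_Q/(2K)$. One
value of $\nu$ serves at most $C(K)$ squares.
\end{proof}

\section{The Clusters of $E$}

Choose a point $a_A$ in each cluster $A$. For a proper cluster, write
$L(A):=\log(D(A)/d(A))$.

\begin{lem}\label{l:overlap}
For each dyadic square $Q$, at most $C$ clusters $A$ meet $Q$ and satisfy
$d(A)\le\delta_Q$ and $D(A)\ge\delta_Q/8$.
\end{lem}

\begin{proof}
A cluster containing $x$ has the form $E\cap B(x,r)$. Hence two clusters are nested
or disjoint. If three of the clusters in question satisfied
$A\subsetneq A'\subsetneq A''$, then
\[
 \delta_Q\ge d(A'')\ge D(A')>100\,d(A')\ge100\,D(A)>\delta_Q,
\]
which is absurd. So they split into two families of pairwise disjoint clusters.
Within each family the mutual distances are at least $\delta_Q/8$, and every member
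meets $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}(a)]
Clearly $\cB(E)\le\cB(\Gamma)$. Let $A$ be a proper cluster and put $t_j=2^jd(A)$.
Let $J$ be the least integer with $t_J\ge2D(A)$. Then $t_J<4D(A)$ and $J\le CL(A)$.

The connected set $\Gamma$ contains $a_A$ and a point at distance at least $D(A)$
from it. So for $1\le j\le J$ it has a chord of length $t_j/4$ starting at $a_A$.
List these chords in order, preceded by the inner chord of $A$ and followed by the
outer chord. Lemma \ref{l:chord}, applied to consecutive entries, gives
$\theta(A)\le C\sum_{j=1}^J\beta_\Gamma(a_A,t_j)$. By the Cauchy--Schwarz inequality,
\[
 \frac{\theta(A)^2}{L(A)}\le C\sum_{j=1}^J\beta_\Gamma(a_A,t_j)^2 .
\]
By Lemma \ref{l:overlap}, the discs $B(a_A,t_j)$, taken over all $A$ and $j$, form a
sparse family. Lemma \ref{l:sparse} now gives $\cT(E)\le C\cB(\Gamma)$.
\end{proof}

\begin{remark}
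The term $\cT$ cannot be omitted. Given $0<\eta_j\le10^{-3}$, let
\[
 A_j=\{2^{-j},\,2^{-j}(1+i\eta_j)\},\qquad E=\{0\}\cup\bigcup_{j\ge1}A_j .
\]
The proper clusters are the $A_j$, with $\theta(A_j)=\pi/2$ and
$L(A_j)=\log(1/(2\eta_j))$. If $\beta_E(Q)\neq0$, then every $A_j$ meeting $3Q$ has
$2^{-j}\le C\delta_Q$. So there are at most $C$ such squares of each size, and
comparison with the real axis gives
\[
 \beta_E(Q)^2\le\sum_{2^{-j}\le C\delta_Q}(2^{-j}\eta_j/\delta_Q)^2 .
\]
Hence $\cB(E)\le C\sum\eta_j^2$. By Theorem \ref{t:1}, $E$ lies on a Weil--Petersson
curve exactly when $\sum 1/\log(1/\eta_j)<\infty$. Taking $\eta_j=2^{-j}\eta$ with
$\eta$ small, we get sets with $\cB(E)$ arbitrarily small that lie on no
Weil--Petersson curve.
\end{remark}

\section{Groups of Squares}

Let $\cQ(E)$ be the set of dyadic squares that meet $E$. Fix $x_Q\in E\cap Q$ for
each of them. We call $Q\in\cQ(E)$ \easy{} if there is $y_Q\in E$ with
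\[
 \delta_Q\le|y_Q-x_Q|\le300\,\delta_Q ,
\]
and \hard{} if there is none. For a \hard{} square, the compact set
$A_Q:=E\cap B(x_Q,\delta_Q)$ satisfies
\begin{equation}\label{e:hard}
 d(A_Q)\le2\delta_Q,\qquad D(A_Q)\ge299\,\delta_Q ,
\end{equation}
so it is a cluster. The \underline{group} of a cluster $A$ is
\[
 \GP(A):=\{Q\ \hard{}: A_Q=A\}.
\]
All its members meet $A$. Thus \eqref{e:hard} implies the following.

\begin{lem}\label{l:group}
The squares of $\GP(A)$ have sides between $d(A)/2$ and $D(A)$, and at most $C$ of
them have any given side. If $A$ is proper, then $\#\GP(A)\le CL(A)$.
\end{lem}

\section{Assigning Directions to Squares}

\begin{define}
A \emph{direction field} on a nonempty closed set $E$ is a family of directions
$(\omega_Q)_{Q\in\cQ(E)}$. Its \emph{defect} at $Q$ is the least $\eps_Q\ge0$ such
that:
\begin{itemize}
\item[(D1)] $|\im(e^{-i\omega_Q}(y-y'))|\le\eps_Q\delta_Q$ for all $y,y'\in E\cap5Q$;
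\item[(D2)] $\angle(\omega_Q,\omega_{Q'})\le\eps_Q$ whenever $Q'\in\cQ(E)$ meets $5Q$
and $\delta_{Q'}\in\{\delta_Q,2\delta_Q\}$.
\end{itemize}
\end{define}

\begin{lem}\label{l:field}
Every closed set $E$ with $\#E\ge2$ has a direction field with
$\sum_Q\eps_Q^2\le C\cS(E)$.
\end{lem}

\begin{proof}
For a proper cluster $A$, put $s(A)=\theta(A)/L(A)$. Let $\omega_A(t)$, $t>0$, be a
direction that turns at constant speed $s(A)$ with respect to $\log t$, and agrees
with the inner chord at $t=d(A)$ and with the outer chord at $t=D(A)$. A cluster
that is not proper has exactly one of these two chords. For such a cluster, let
$\omega_A(t)$ be the direction of that chord for all $t$, and put $s(A)=0$.

If $Q$ is \easy{}, let $\omega_Q$ be the direction of $y_Q-x_Q$, and put
$s_Q=b_Q=0$. If $Q\in\GP(A)$, put
\[
 \omega_Q=\omega_A(\delta_Q),\qquad s_Q=s(A),\qquad
 b_Q=\frac{d(A)}{\delta_Q}\,\beta_E(a_A,2d(A)),
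\]
where $b_Q=0$ if $d(A)=0$. We claim that
\begin{equation}\label{e:defect}
 \eps_Q\le C\Big(\beta_E(x_Q,C\delta_Q)+b_Q+\max_{Q'}s_{Q'}\Big),
\end{equation}
the maximum being over the squares $Q'$ in (D2), which include $Q$. Write
$\delta=\delta_Q$.

We first check (D1). For \easy{} $Q$ it follows from Lemma \ref{l:chord}. If
$Q\in\GP(A)$, then $E\cap5Q\subset A$, so we may assume $d:=d(A)>0$. Comparing
$\omega_Q$ with the inner chord, we bound the left side of (D1) by
\[
 Cd\,\beta_E(a_A,2d)+d\,s(A)\,|\log(\delta/d)|\le C\delta\,(b_Q+s_Q).
\]

Next we check (D2). Note that $|x_Q-x_{Q'}|\le8\delta$. Suppose that one of $Q,Q'$
belongs to a group $\GP(A)$ with $d(A)<\delta$ and $D(A)>600\delta$. Then
$x_Q,x_{Q'}\in A$, so both squares belong to $\GP(A)$, and
$\angle(\omega_Q,\omega_{Q'})\le s(A)\log2$.

In the remaining case, by \eqref{e:hard}, the cluster $A$ of any \hard{} square
among $Q,Q'$ has $\delta\le d(A)\le4\delta$ or $\delta\le D(A)\le600\delta$. The
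direction of that square is then within $Cs(A)$ of the direction of a chord of $E$
that has length at least $\delta$ and lies in $B(x_Q,C\delta)$. The direction of an
\easy{} square is exactly that of such a chord. Lemma \ref{l:chord} completes the
proof of \eqref{e:defect}.

We now sum one group at a time. By Lemmas \ref{l:group}, \ref{l:overlap} and
\ref{l:sparse},
\begin{align*}
 \sum_Qs_Q^2&\le C\sum_{A\text{ proper}}L(A)s(A)^2=C\cT(E),\\
 \sum_Qb_Q^2&\le C\sum_{A:\,d(A)>0}\beta_E(a_A,2d(A))^2\le C\cB(E).
\end{align*}
Lemma \ref{l:sparse} also handles the first term of \eqref{e:defect}. Finally, each
$Q'$ occurs in \eqref{e:defect} for at most $C$ squares $Q$.
\end{proof}

\section{Constructing the Curve}\label{s:curve}

This section proves the following lemma. Together with Lemma \ref{l:field}, it gives
Theorem \ref{t:3}(b).

\begin{lem}\label{l:curve}
Suppose that a nonempty closed set $E$ has a direction field with $\eps_Q\le\eps_0$
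for all $Q$. Then $E$ lies on a curve $\Gamma$ through $\infty$ which is smooth away
from $E$ and satisfies $\cB(\Gamma)\le C\sum_Q\eps_Q^2$.
\end{lem}

\subsection*{Ordering the set}

We first choose unit vectors $u_Q=\pm e^{i\omega_Q}$. Along the tower of dyadic
squares containing a point $x\in E$, there are exactly two choices of signs for
which consecutive vectors are within $\eps_0$ of each other. Fix one choice for a
base point $x_0\in E$. For any other $x$, take the choice that is within $\eps_0$ of
the choice for $x_0$ at all large sizes; it exists by (D2). This defines $u_Q$
consistently, because two towers that share a square share all larger ones.

Suppose that $Q,Q'\in\cQ(E)$ have equal sides and $Q'$ meets $5Q$. The same is then
true of their ancestors of any given size. At each size the two vectors are nearly
equal or nearly opposite. The alternative cannot change between consecutive sizes,
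and at large sizes they are nearly equal. So $u_Q$ and $u_{Q'}$ are nearly equal. If
instead $\delta_{Q'}=2\delta_Q$, compare both squares with the parent of $Q$. We
conclude that
\begin{equation}\label{e:lift}
 |u_Q-u_{Q'}|\le\eps_Q\quad\text{for all $Q,Q'$ as in (D2).}
\end{equation}

Write $u(x,t)=u_{Q(x,t)}$ for $x\in E$. A bounded number of applications of
\eqref{e:lift} gives
\begin{equation}\label{e:slow}
 |u(x,s)-u(y,t)|\le C\eps_0\quad\text{if }|x-y|\le10^3r\text{ and }
 s,t\in[10^{-3}r,10^3r].
\end{equation}
For distinct $x,y\in E$, condition (D1) gives
\begin{equation}\label{e:order}
 \frac{y-x}{|y-x|}=\pm u(x,|y-x|)+O(\eps_{Q(x,|y-x|)}).
\end{equation}
We write $x\prec y$ if the sign is $+$. By \eqref{e:slow}, exactly one of $x\prec y$
and $y\prec x$ holds, and the relation $\prec$ is open in $E\times E$.

\begin{lem}\label{l:order}
If $x\prec y\prec z$, then $x\prec z$ and $|z-x|\ge0.9\max\{|y-x|,|z-y|\}$.
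\end{lem}

\begin{proof}
Let $r\ge s$ be the two distances on the right, and let $u=u(y,r)$. If $s\ge r/10$,
then $z-x=(r+s)u+O(\eps_0r)$ by \eqref{e:slow} and \eqref{e:order}. If $s<r/10$,
then $|z-x-ru|\le r/10+C\eps_0r$ and $|z-x|\geq r-s$. In both cases
$0.9r\le|z-x|\le2r$, and $(z-x)/|z-x|$ is within $1/2$ of $u$. So $x\prec z$ by
\eqref{e:slow}.
\end{proof}

Thus $\prec$ is a linear order, and its intervals
$E[x,z]=\{y\in E: x\preceq y\preceq z\}$ are compact.

\subsection*{Filling the gaps}

A \underline{gap} is a pair $a\prec b$ with no point of $E$ in between. Its length
is $\ell=|b-a|$. If $E$ has a last point $a$, we add a gap $(a,+\infty)$ of length
$\ell=\infty$, and we treat a first point in the same way.

Fix a smooth $\chi\ge0$ supported in $(1/2,2)$ with $\sum_{j\in\Z}\chi(2^{-j}t)=1$
for $t>0$. Let $p\in E$ be an endpoint of a gap $(a,b)$. Define
\[
 v_j=\begin{cases}u(p,2^j),&2^j\le\ell/8,\\ (b-a)/\ell,&2^j>\ell/8,\end{cases}
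 \qquad U(t)=\sum_j\chi(2^{-j}t)v_j ,
\]
and let
\[
 w(t)=p\pm tU(t)\qquad(0<t\le\ell/2,\ t<\infty),
\]
with the sign $+$ if $p=a$ and $-$ if $p=b$. We call $w(t)$ the point of
\underline{height} $t$ over $p$. By \eqref{e:lift} and \eqref{e:order},
\begin{equation}\label{e:U}
 |U(t)-u(p,t)|+t|U'(t)|+t^2|U''(t)|
 \le C\sum_{P\ni p,\ t/2\le\delta_P\le32t}\eps_P\le C'\eps_0 .
\end{equation}
In particular, both $|w'(t)|$ and $\frac{d}{dt}|w(t)-p|$ equal $1+O(\eps_0)$.

For a finite gap, $U(t)=(b-a)/\ell$ when $t\ge\ell/4$. The two halves therefore lie
in the closed discs of radius $\ell/2$ about $a$ and $b$, and they form one smooth
simple arc whose middle part is straight. So every gap, finite or not, now carries a
smooth simple \underline{gap arc}. Let $\Gamma$ be the union of $E$ and all the gap
arcs.

\begin{lem}\label{l:sep}
Let $w$ be a point of height $t$ on a gap arc. Then $t/2\le\dist(w,E)\le1.1t$, and
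$B(w,t/10)$ meets no other gap arc.
\end{lem}

\begin{proof}
Reversing all the $u_Q$ if necessary, we may assume that $w$ lies over the left
endpoint of its gap $(a,b)$. Put $\xi(z)=t^{-1}\re\big(\overline{u(a,t)}(z-a)\big)$.
Then $\xi(w)=1+O(\eps_0)$ and $|w-a|\le1.1t$. By \eqref{e:slow} and \eqref{e:order},
\begin{equation}\label{e:mono}
 \xi(y')-\xi(y)\ge0.99\,|y'-y|/t
\end{equation}
whenever $y\prec y'$ lie in $E\cap B(a,100t)$ and $|y'-y|\ge t/10$. If $y\succeq b$,
then $|y-a|\ge0.9\ell\ge1.8t$ by Lemma \ref{l:order}. Hence, for
$y\in E\cap B(a,100t)$,
\begin{equation}\label{e:sides}
 \xi(y)\le0.1\ \text{ if }y\preceq a,\qquad \xi(y)\ge1.7\ \text{ if }y\succeq b .
\end{equation}
This proves the first assertion.

Suppose that $w'\in B(w,t/10)$ has height $t'$ over an endpoint $p$ of another gap
$(a',b')$. The first assertion, applied to $w$ and $w'$, gives $t/3\le t'\le3t$.
Hence $|p-a|\le5t$ and $\xi(w')=\xi(p)\pm t'/t+O(\eps_0)$, with the sign $+$ exactly
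when $p=a'$.

Assume first that $b'\preceq a$. If $p=b'$, then $\xi(w')\le\xi(b')$. If $p=a'$,
then $2t'\le|b'-a'|\le6t$ by Lemma \ref{l:order}, and \eqref{e:mono} again gives
$\xi(w')\le\xi(b')$. So $\xi(w')\le0.1$ by \eqref{e:sides}. If instead
$b\preceq a'$, the same two cases give $\xi(w')\ge\xi(a')\ge1.7$. Both conclusions
contradict $|\xi(w')-1|\le0.2$.
\end{proof}

We check that $\Gamma$ is a curve through $\infty$. A linear order with open rays on
a separable metric space is induced by a continuous real function \cite{De}. So for
$x\prec z$ there is an increasing homeomorphism from a compact subset of $\R$ onto
$E[x,z]$. The bounded complementary intervals of that subset correspond to the gaps
in $E[x,z]$. Extend the map over each interval by a parametrization of the gap arc.
The extension is continuous because a gap arc has diameter at most $2\ell$, and it
is injective by Lemma \ref{l:sep}. The resulting arcs, together with the arcs of the
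infinite gaps, exhaust $\Gamma$.

The arc of an infinite gap tends to $\infty$. If $E$ has no last point, then
$\{y\succeq x_0\}$ is closed and not compact, so it is unbounded. Let
$y\succ x_0$. Every $p\succeq y$ satisfies $|p-x_0|\ge0.9|y-x_0|$, and every point
$w$ over $p$ satisfies $|p-x_0|\le4|w-x_0|$ by Lemma \ref{l:sep}. So this end of
$\Gamma$ tends to $\infty$ as well. The other end is treated in the same way. Thus
$\Gamma$ is a curve through $\infty$. It is smooth away from $E$ by Lemma
\ref{l:sep}.

\subsection*{Summing the $\beta$-numbers}

Let $Q$ be a dyadic square such that $3Q$ meets $\Gamma$, and write
$\delta=\delta_Q$.

\emph{Case 1: $\dist(Q,E)\le1000\,\delta$.} Pick $x\in E$ within $C\delta$ of $Q$.
By Lemma \ref{l:sep}, a point of $\Gamma\cap3Q$ is either a point $p\in E$, or a
point of height $t\le C\delta$ over some $p\in E$. In both cases $|p-x|\le C\delta$.
Let $R=Q(x,C'\delta)$, with $C'$ so large that always $p\in5R$ and $32t\le\delta_R$.
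By (D1), \eqref{e:lift} and \eqref{e:U}, the distance from our point to the line
$x+\R u_R$ is at most
\[
 \eps_R\delta_R+t|U(t)-u_R|
 \le C\eps_R\delta_R+C\sum_{P\ni p,\ \delta_P\le\delta_R}\delta_P\eps_P,
\]
where the term in $t$ is absent for points of $E$. The Cauchy--Schwarz inequality
gives
\[
 \beta_\Gamma(Q)^2\le C\sum_{P\in\cQ(E),\ P\subset CQ}\frac{\delta_P}{\delta_Q}\,\eps_P^2 .
\]
For fixed $P$, the sum of $\delta_P/\delta_Q$ over the squares $Q$ with
$P\subset CQ$ is bounded. So Case 1 contributes at most $C\sum\eps_P^2$.

\emph{Case 2: $\dist(Q,E)>1000\,\delta$.} Pick $w\in\Gamma\cap3Q$, of height $t$
over $p$. Then $t\ge900\,\delta$, so $\Gamma\cap3Q$ lies on a single gap arc. If it
meets both halves of that arc, all its points have height at least
$\ell/2-10\delta\ge\ell/4$, and $\beta_\Gamma(Q)=0$. Otherwise its points lie over
$p$, at heights within $10\delta$ of $t$. Taylor's theorem and \eqref{e:U} then give
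\[
 \beta_\Gamma(Q)\le C\,\frac{\delta}{\delta_P}\,\eps_P
 \qquad\text{for some $P\ni p$ with }t/4\le\delta_P\le64t .
\]

Fix $P$. The points $w$ that lead to $P$ lie in $CP$, so at most $C$ of the
corresponding discs $B(w,t/10)$ cover them all. By Lemma \ref{l:sep}, each such disc
meets $\Gamma$ only at points of one gap arc with heights at most $3t$. Hence these
points $w$ lie on at most $C$ curves of length at most $C\delta_P$. So at most
$C\delta_P/\delta$ squares of side $\delta$ lead to $P$. Summing over dyadic
$\delta\le\delta_P$ and then over $P$, we find that Case 2 also contributes at most
$C\sum\eps_P^2$. Lemma \ref{l:curve} is proved. \qed

\section{The Energy of a Curve}

In this section we prove Theorem \ref{t:3}(d). Let $\Gamma$ be a curve through
$\infty$. Let $\Omega$ be the side that $h$ maps onto the upper half-plane, and
orient $\Gamma$ as the boundary of $\Omega$.

\subsection*{The lower bound}

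Assume $I(\Gamma)<\infty$. Viklund and Wang \cite{VW} proved that the curves
$\Gamma_\tau=h^{-1}(\R+i\tau)$, $\tau>0$, satisfy $I(\Gamma_\tau)\le I(\Gamma)$.
Since $3Q$ is open, $\beta_\Gamma(Q)\le\liminf_{\tau\to0}\beta_{\Gamma_\tau}(Q)$. By
Fatou's lemma, we may therefore assume that $\Gamma$ is real analytic.

Then $V=|h'|/h'$ extends to a locally Lipschitz unit vector field on $\C$, equal on
$\Gamma$ to the unit tangent. Its gradient has length $G=|h''/h'|$, and
$\int G^2=\pi I(\Gamma)$. Green's theorem for the field $gV$ on $\Omega$ gives
\begin{equation}\label{e:green}
 \int_\Gamma g\,ds\le C\int_\C\big(|\nabla g|+|g|\,G\big)
\end{equation}
for every compactly supported real Lipschitz function $g$.

\begin{lem}\label{l:tilt}
For $x\in\Gamma$ and $r>0$, we have $\beta_\Gamma(x,r)\le C\alpha$, where
$\alpha=r^{-1}\int_{B(x,10r)}G$.
\end{lem}

\begin{proof}
We may assume that $\alpha$ is small. By the Poincar\'e inequality there is a unit
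vector $e$ with $\int_{B(x,10r)}|V-e|\le C\alpha r^2$. Normalize so that $x=0$ and
$e=1$. Applying \eqref{e:green} to $|V-1|$ times a cutoff function, we obtain
\begin{equation}\label{e:tilt}
 \int_{\Gamma\cap B(0,9r)}|V-1|\,ds\le C\alpha r .
\end{equation}
Let $\gamma$ be the arclength parametrization of $\Gamma$ with $\gamma(0)=0$. If
$\gamma(s_0)\in B(0,r)$, then \eqref{e:tilt} gives
\begin{equation}\label{e:strand}
 |\gamma(s)-\gamma(s_0)-(s-s_0)|\le C\alpha r\qquad\text{for }|s-s_0|\le8r .
\end{equation}
By \eqref{e:strand} with $s_0=0$, it suffices to show that $\gamma(s_0)\in B(0,r)$
forces $|s_0|\le8r$.

Suppose not. The subarcs $|s|\le4r$ and $|s-s_0|\le4r$ are then disjoint. By
\eqref{e:strand}, both cross the rectangle $\Pi=[-r,r]\times[-2r,2r]$ from left to
right. So $\Gamma\cap\Pi$ has length at least $4r$. On the other hand, along almost
every vertical line the crossings of $\Gamma=\partial\Omega$ alternate in sign.
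Hence $\int_{\Gamma\cap\Pi}\re V\,ds\le2r$. By \eqref{e:tilt}, the length of
$\Gamma\cap\Pi$ is at most $2r+C\alpha r$, a contradiction.
\end{proof}

Let $\cM$ be the Hardy--Littlewood maximal operator. Lemma \ref{l:tilt} gives
\[
 \beta_\Gamma(Q)\le C\delta_Q\,\cM G(z)\qquad(z\in Q).
\]
The squares with $\beta_\Gamma(Q)\ge1/100$ each contribute at most $C$ to
$\cB(\Gamma)$, and their number is at most
\[
 \int_\C\ \sum_{Q\ni z,\ \delta_Q\cM G(z)\ge c}\delta_Q^{-2}\,dz\le C\int_\C(\cM G)^2 .
\]
If $0<\beta_\Gamma(Q)<1/100$, the set $F_Q=\{z\in Q:\dist(z,\Gamma)\ge\delta_Q/10\}$
has area at least $\delta_Q^2/2$. So $\beta_\Gamma(Q)^2\le C\int_{F_Q}(\cM G)^2$.
The sets $F_Q$ have bounded overlap, since $\dist(\cdot,\Gamma)$ is comparable to
$\delta_Q$ on $F_Q$. The maximal theorem now gives $\cB(\Gamma)\le CI(\Gamma)$.

\subsection*{The upper bound}

Now let $\Gamma$ be any curve through $\infty$ with $\cB(\Gamma)<\infty$. Let $\psi$
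be a branch of $-\arg h'$ on $\Omega$. The two sides of $\Gamma$ play symmetric
roles, so it suffices to prove $\int_\Omega|\nabla\psi|^2\le C\cB(\Gamma)$.

A small $\beta$-number does not exclude several strands of $\Gamma$ lying close
together. We first show that this seldom happens. Let $Z$ be the set of centers of
the dyadic squares with $\beta_\Gamma(Q)\ge1/200$, so that $\#Z\le C\cB(\Gamma)$. A
closed rectangle is \underline{doubly crossed} if it contains two disjoint subarcs
of $\Gamma$, each joining its two short sides.

\begin{lem}\label{l:double}
If a rectangle with center $z$, length $t$ and width at most $t/10$ is doubly
crossed, then $Z$ meets $B(z,5t)$.
\end{lem}

\begin{proof}
If $\beta_\Gamma(z,t)\ge1/100$, then $Z$ meets $B(z,2t)$ by \eqref{e:disc}, and we
stop. Otherwise both subarcs lie within $t/100$ of a line. The endpoints of the
first are at least $t$ apart, and the endpoints of the second are within $t/10$ of
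them. So the projections of the subarcs onto the line share an interval of length
$t/2$. Suitable pieces of the two subarcs then doubly cross a rectangle of length
$t/2$ and width $t/50$, whose center is within $t$ of $z$.

We repeat the argument with the new rectangle. The process stops, since otherwise
the two original subarcs would have a common point. The point of $Z$ found at the
last step lies within $4t$ of $z$.
\end{proof}

\begin{lem}\label{l:straight}
For each $\kappa>0$ there is $N\ge10$, depending only on $\kappa$, with the
following property. Let $z\in\Omega$, let $x$ be a nearest point of $\Gamma$, and
let $\omega\in\R$. Use the coordinate $\zeta=e^{-i\omega}(\,\cdot-x)/|z-x|$, and put
$\eta=10^{-4}/N$. Suppose that
\begin{itemize}
\item[(i)] $\Gamma\cap B(0,3N)\subset\{|\im\zeta|\le\eta\}$, and
\item[(ii)] no rectangle $[s,s+1/N]\times[-\eta,\eta]$ in $B(0,3N)$ is doubly crossed.
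\end{itemize}
Then $\angle(\psi(z),\omega)\le\kappa$.
\end{lem}

\begin{proof}
We work in the coordinate $\zeta$, where the claim is that $\arg h'(z)$ is within
$\kappa$ of $\pi\Z$. The point $0$ divides $\Gamma$ into halves $\Gamma^\pm$. Follow
each half from $0$ until $|\re\zeta|=2N$ for the first time, and call the resulting
arcs $\sigma^\pm$. We use (ii) three times.

First, $\sigma^+$ and $\sigma^-$ end on opposite sides. Otherwise both would cross
the rectangle over $[1,1+1/N]$, or both would cross its mirror image. It follows
that every point of $[-N,N]$ is within $\eta$ of $\Gamma$. Since
$\dist(z,\Gamma)=|z|=1$, we get $|\im z|\ge1-\eta$. Adding $\pi$ to $\omega$ if
necessary, we assume $\im z>0$. We label the halves so that $\sigma^\pm$ ends on
$\re\zeta=\pm2N$.

Second, $\pm\re\zeta>-2/N$ on $\sigma^\pm$. Otherwise both arcs would cross the
rectangle over $[1/N,2/N]$, or both would cross its mirror image.

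Third, $\Gamma\cap B(0,N)\subset\sigma^+\cup\sigma^-$. From any other point of
$\Gamma\cap B(0,N)$, the curve would continue to $\infty$ without meeting
$\sigma^+\cup\sigma^-$. This would give a second crossing of the rectangle over
$[N,N+1/N]$ or of its mirror image.

Suppose that the lemma fails for a sequence of configurations with $N\to\infty$.
Then $z\to i$, and $\Omega$ contains $B(0,N)\cap\{\im\zeta>\eta\}$. The harmonic
function $v=\arg(h-h(0))$ takes values in $(0,\pi)$. It has constant boundary values
$v^\pm$ on $\Gamma^\pm\setminus\{0\}$, with $\{v^+,v^-\}=\{0,\pi\}$. Pass to a
subsequence along which $v^\pm$ are fixed and $v$ converges locally uniformly on the
upper half-plane to a function $v_\infty$.

Beurling's estimate \cite{GM} says that, in a simply connected domain, the harmonic
measure at $\zeta$ of the part of the boundary outside $B(\zeta,R)$ is at most
$C(\dist(\zeta,\partial\Omega)/R)^{1/2}$. Taking $\zeta=s+iy$ and $R=|s|/2$, we
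obtain
\[
 |v_\infty(s+iy)-v^\pm|\le C(y/|s|)^{1/2}\qquad(\pm s>0,\ y>0).
\]
So the bounded harmonic function $v_\infty$ is $\arg\zeta$ or $\pi-\arg\zeta$. At
the point $z$, therefore, $\arg(h-h(0))\to\pi/2$, while $h'/(h-h(0))=v_y+iv_x$ tends
to $i$ or $-i$. Hence $\arg h'(z)\to0$ modulo $\pi$, a contradiction.
\end{proof}

Take a Whitney decomposition of $\Omega$ into dyadic squares $W$ with centers $z_W$,
and a corresponding partition of unity $\{\chi_W\}$; see \cite[Chapter VI]{S}. Let
$\omega_W$ be the direction of a chord of $\Gamma$ that has length $\delta_W$ and
starts at a point of $\Gamma$ nearest to $z_W$.

\begin{lem}\label{l:except}
For each $\kappa>0$, all but at most $C(\kappa)\cB(\Gamma)$ squares $W$ satisfy
$\angle(\psi,\omega_W)\le\kappa$ on $\overline W$.
\end{lem}

\begin{proof}
Take $N$ from Lemma \ref{l:straight} for $\kappa/2$, and take $K$ large in terms of
$N$ and $\kappa$. Discard the squares $W$ for which
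\[
 \beta_\Gamma(z_W,K\delta_W)\ge K^{-3}\qquad\text{or}\qquad
 \diam(Z\cap KW)\ge\delta_W/K .
\]
By Lemmas \ref{l:sparse} and \ref{l:count}, there are at most $C(K)\cB(\Gamma)$ of
them.

Let $W$ be any other square and let $z\in\overline W$. Then $\rho=\dist(z,\Gamma)$
is comparable to $\delta_W$. Let $\omega$ be the direction of a line that realizes
$\beta_\Gamma(z_W,K\delta_W)$. Then $\angle(\omega,\omega_W)\le CK^{-2}\le\kappa/2$,
and hypothesis (i) of Lemma \ref{l:straight} holds.

Suppose that a rectangle in hypothesis (ii) were doubly crossed. In the original
coordinates, its two end pieces of length $t=\rho/(100N)$ and width $t/50$ would be
doubly crossed too. Lemma \ref{l:double} would give two points of $Z\cap KW$ at
distance at least $89t\ge\delta_W/K$, and $W$ would have been discarded. So (ii)
holds, and Lemma \ref{l:straight} applies.
\end{proof}

Let $\varphi_W\in\R$ be a representative of $\omega_W$ nearest to $\psi(z_W)$, and
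set $\varphi=\sum_W\varphi_W\chi_W$. If $W$ satisfies the conclusion of Lemma
\ref{l:except} with $\kappa\le1/10$, then by continuity
\begin{equation}\label{e:close}
 |\psi-\varphi_W|\le\kappa\quad\text{on }\overline W .
\end{equation}

Let $W,W'$ be touching squares. If both satisfy \eqref{e:close} with $\kappa=1/10$,
then $|\varphi_W-\varphi_{W'}|\le1/5$. In that case Lemma \ref{l:chord} gives
\[
 |\varphi_W-\varphi_{W'}|=\angle(\omega_W,\omega_{W'})\le C\beta_\Gamma(z_W,C\delta_W).
\]
There are at most $C\cB(\Gamma)$ other touching pairs. For these, Koebe's estimate
$|h''/h'|\le4/\dist(\cdot,\Gamma)$ gives $|\varphi_W-\varphi_{W'}|\le C$. By Lemma
\ref{l:sparse},
\[
 \int_\Omega|\nabla\varphi|^2
 \le C\sum_{W,W'\text{ touching}}|\varphi_W-\varphi_{W'}|^2\le C\cB(\Gamma).
\]

Finally, put $g=\psi-\varphi$. For each $\kappa\le 1/10$, \eqref{e:close} holds for
all but finitely many $W$. So $\{|g|\ge\tau\}$ is a compact subset of $\Omega$ for
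every $\tau>0$. Testing the harmonic function $\psi$ against
$\operatorname{sgn}(g)(|g|-\tau)_+$ gives
$\int_{\{|g|>\tau\}}\nabla\psi\cdot\nabla g=0$. Hence
\[
 \int_{\{|g|>\tau\}}|\nabla\psi|^2\le\int_{\{|g|>\tau\}}|\nabla\varphi|^2 .
\]
Let $\tau\to0$, and note that $\nabla\psi=\nabla\varphi$ almost everywhere on
$\{g=0\}$. We obtain $\int_\Omega|\nabla\psi|^2\le C\cB(\Gamma)$, which proves
Theorem \ref{t:3}(d). \qed

\section{Removing the Smallness Assumption}

It remains to treat compact sets for which $\cS(E)$ is merely finite. We apply Lemma
\ref{l:curve} locally and then join the pieces.

\begin{lem}\label{l:local}
Let $E$ be compact, with $\#E\ge2$ and $\cS(E)<\infty$. There is $\rho>0$ such that,
for each $x\in E$, the set $E_x=E\cap\overline{B(x,\rho)}$ lies on a curve
$\Gamma_x$ through $\infty$ which is smooth away from $E$ and has
$\cB(\Gamma_x)<\infty$.
\end{lem}

\begin{proof}
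Take the direction field of Lemma \ref{l:field}. Since $\sum\eps_Q^2<\infty$, there
is a power of two $\rho$ such that $\eps_Q\le\eps_0/2$ whenever $\delta_Q\le\rho$.
Let $R=Q(x,\rho)$, so that $E_x\subset5R$. Define a direction field on $E_x$ by
keeping $\omega_Q$ when $\delta_Q<\rho$ and using $\omega_R$ when $\delta_Q\ge\rho$.

Its defect at $Q$ is at most $\eps_Q$ if $\delta_Q<\rho/2$, at most $\eps_Q+\eps_R$
if $\delta_Q=\rho/2$, and at most $\eps_R\rho/\delta_Q$ if $\delta_Q\ge\rho$. At most
$C$ squares of each side $\delta\ge\rho/2$ meet $E_x$. So the new defects are square
summable and bounded by $\eps_0$, and Lemma \ref{l:curve} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}(c)]
Let $F$ be the compact set of points of $E$ that have no open neighborhood in $E$
homeomorphic to an open interval. Inside $B(x,\rho)$, the set $F$ coincides with the
boundary of $E_x$ relative to $\Gamma_x$, which is nowhere dense in $\Gamma_x$. So
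$F$ is totally disconnected. We can therefore split $F$ into finitely many disjoint
compact sets $F_k$, and choose points $x_k\in E$ and disjoint open sets $O_k$ with
$F_k\subset O_k\subset B(x_k,\rho)$.

Let $J_k\subset O_k$ be a finite union of disjoint closed subarcs of $\Gamma_{x_k}$
whose interior relative to $\Gamma_{x_k}$ contains $F_k$. Put
\[
 M=E\cup\bigcup_kJ_k .
\]
Then $M\cap O_k\subset\Gamma_{x_k}$, and $M$ has the following local structure.
\begin{itemize}
\item Near a point outside all the $J_k$, it coincides with $E$ and is an open arc.
\item Near an interior point of $J_k$, it coincides with $\Gamma_{x_k}$. The same
holds near an endpoint of $J_k$ that belongs to $E$, since such a point is not in $F$.
\item Near any other endpoint of $J_k$, it is a smooth half-open arc.
\end{itemize}
Thus $M$ is a compact one-dimensional manifold with boundary. It is smooth away from
$E$, and its boundary points are not in $E$. Its components are finitely many arcs
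and Jordan curves. By hypothesis, none of these Jordan curves is contained in $E$.
From each of them we delete a short open arc whose closure misses $E$. Now $E$ is
covered by finitely many disjoint arcs, each smooth near its endpoints.

The complement of finitely many disjoint arcs in the plane is connected. So any two
endpoints can be joined in this complement by a simple arc that continues both ends
smoothly: prolong the ends slightly, connect them by a simple polygonal path, and
round off the corners. We join different arcs one pair at a time until a single arc
remains, and then join its two ends. The result is a Jordan curve $\Gamma\supset E$.
Near each of its points, $\Gamma$ is smooth or lies on some $\Gamma_x$.

By compactness, for all small $Q$ the set $\Gamma\cap3Q$ lies on one of finitely
many curves $\Gamma_x$, or on one of finitely many compact smooth arcs. The former
have finite $\beta$-sums. For a smooth arc, each of the $O(1/\delta)$ relevant
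squares of side $\delta$ contributes $O(\delta^2)$, with constants depending on the
arc. So the small squares contribute a finite amount to $\cB(\Gamma)$. The remaining
squares do too, since $\beta_\Gamma(Q)\le\diam(\Gamma)/\delta_Q$ and only boundedly
many of each size have $3Q\cap\Gamma\ne\emptyset$. Hence $\cB(\Gamma)<\infty$, and
Theorem \ref{t:3} is proved.
\end{proof}

\end{document}
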